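\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newcounter{step}
\newcommand{\step}[1]{\par\vspace{8pt}\noindent\stepcounter{step}\fbox{\textbf{\thestep}}~\textbf{#1}\quad}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\startproof}{\setcounter{step}{0}\noindent\textbf{Proof}\quad}
\newcommand{\stopproof}{\hfill$\blacksquare$\par\medskip}
\newcommand{\stopstep}{\hfill$\Box$\par}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\Db}{\overline{\mathbb D}}
\newcommand{\DD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lambda_*}

\title{Real-analytic time-periodic solutions to the 2D incompressible Euler equations in deformed discs}
\author{Claude}
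\date{Autonomous unpublished manuscript}
\begin{document}
\numberwithin{equation}{section}
\maketitle

\begin{abstract}
As far as we know, all smooth time-periodic solutions found so far for the
unforced Euler equations in a bounded planar domain are made of pieces in rigid
motion. We construct periodic solutions of a different kind. They are
real-analytic in space and time, up to the boundary, and no part of their
vorticity moves rigidly. They exist in all small analytic deformations of the
disc which are not elliptic to first order, and no symmetry is assumed.
As in the work of Choffrut and \v Sver\'ak on steady-states, the profile of the
vorticity is treated as an unknown function. It is chosen so that all fluid
particles have the same frequencies.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background}
Let $\Omega\subset\R^2$ be a smooth, bounded, simply connected domain. An ideal
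fluid filling $\Omega$ has velocity $\nabla^\perp\psi=(-\psi_{x_2},\psi_{x_1})$,
where
\begin{equation}\label{euler}
\omega_t+\{\psi,\omega\}=0,\qquad \Delta\psi=\omega,\qquad
\psi\ \text{constant on}\ \partial\Omega ,
\end{equation}
and $\{f,g\}=f_{x_1}g_{x_2}-f_{x_2}g_{x_1}$.
Near the Couette flow the vorticity mixes and the velocity converges to a
steady-state \cite{BM}. For general data, conjectures of \v Sver\'ak and
Shnirelman predict that the motion relaxes, in a weak sense, to solutions with
precompact orbits, see \cite{DE}. One would therefore like to know what such
solutions can look like. After the steady-states, the first case is that of
time-periodic solutions.

We know of three kinds of examples.
\begin{enumerate}
\item In a domain with a continuous symmetry there are rotating or travelling
waves, which are steady in a moving frame. See for instance \cite{CCG,CL}.
\item Smooth pieces with compact support, each in rigid motion, can be placed
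side by side \cite{CF,EPT,EFR}. This gives periodic and quasi-periodic
solutions. It relies on cut-offs, so it gives no analytic ones.
\item KAM and Nash-Moser methods give periodic and quasi-periodic motions of
vortex patches \cite{BHM,HHM,HHR}. These are not rigid, but the vorticity is
discontinuous.
\end{enumerate}
Smooth quasi-periodic solutions have also been obtained by KAM methods in the
presence of an external force \cite{BaM}. These results leave the following
question open.
\begin{quote}
\textit{Does (\ref{euler}) have a real-analytic time-periodic solution which is
not a rigid motion?}
\end{quote}
To our knowledge the answer was also unknown for smooth solutions whose
vorticity is a Morse function. We show that it is positive in both cases.

The difficulty can be described informally as follows. If $\omega$ has period
$T$, then $\omega(0,\cdot)$ is a first integral of the time-$T$ flow map. In
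general the rotation number of this map varies from one level curve to the
next. The curves with rational rotation number are then dense, and a
perturbation is expected to destroy them. A patch needs only one invariant
curve, and a rigid motion is autonomous in a moving frame. Neither way out is
available to us. Instead, we make the rotation number the same on all level
curves. This is a condition on one function of one variable, so we need a free
function with which to satisfy it.

Such a function is supplied by the idea of Choffrut and \v Sver\'ak \cite{CS}.
They study steady-states $\Delta\psi=F(\psi)$ in annular domains, and show that
the profile $F$ can be traded for the distribution function of the vorticity.
The map from one to the other is a composition to leading order, the remainder
is smoothed by the elliptic equation, and the loss of derivatives is absorbed
by a Nash-Moser iteration. Now the derivative of the distribution function of
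$\psi$ is the time needed to travel round a streamline. Thus $F$ can also be
used to prescribe the frequencies of the particles. We carry this out for
time-dependent flows.

Steady flows in which all particles have the same period are called isochronal
in \cite{DE}, and explicit ones are found among the Ptolemaic flows of
\cite{AY}. Deformations of steady-states by area-preserving maps, with $F$ as
an unknown, are constructed in \cite{CDG}. Our solutions oscillate about an
approximately isochronal flow.

\subsection{Statement of main result}
Let $g(\theta)=\sum_k g_ke^{ik\theta}$ be real-valued and real-analytic, and in
polar coordinates let
\begin{equation}
\Omega_\eps=\{r<1+\eps g(\theta)\}.
\end{equation}
The modes $|k|\le2$ correspond to dilations, translations and elliptic
deformations. Our only assumption is that some other mode is present:
\begin{equation}
(\text{ND})\qquad g_k\neq0\quad\text{for some}\ k\geq3.\notag
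\end{equation}
We call a real number $\beta\geq8$ \textbf{admissible} if
\begin{equation}\label{adm}
|k-\beta j|\geq\frac1{4|j|}\qquad\text{for all integers $k$ and $j\neq0$}.
\end{equation}
This holds when the partial quotients of $\beta$, after the integer part, all
equal $1$ or $2$. Thus every interval $[K,K+1]$, $K\geq8$, contains uncountably
many admissible numbers. We write $\D$ for the unit disc and $R_t$ for the
rotation through the angle $t$.

\begin{theorem}\label{main}
Assume (ND). There exist an integer $m\geq2$ and numbers $\eps_0>0$,
$0<c_-<c_+$ with the following property. Let $0<|\eps|<\eps_0$ and let $\beta$
be admissible with $c_-\leq\eps^2\beta\leq c_+$. Then (\ref{euler}) has a
solution in $\Omega_\eps$ such that:
\begin{enumerate}
\item $\psi$ is real-analytic on $\R\times\overline\Omega_\eps$. It is periodic
in time and not steady, with minimal period $T=2\pi(\beta-1)/(m\beta)$.
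\item There is an analytic $T$-periodic family of diffeomorphisms
$Y_t\colon\Db\to\overline\Omega_\eps$ such that the particle trajectories are
the curves $t\mapsto Y_t(R_ty)$, and $\omega(t,Y_t(y))$ depends only on $|y|$.
If $g_3\neq0$, then $\omega(t,\cdot)$ has exactly one critical point, which is
non-degenerate.
\item No part of the vorticity moves rigidly. That is, there is no family of
Killing fields $K(t)$ of the plane such that $\omega_t+K(t)\cdot\nabla\omega=0$
on a non-empty open subset of $\R\times\Omega_\eps$.
\end{enumerate}
\end{theorem}

\noindent\textbf{Remark}\qquad
Each $\Omega_\eps$ carries uncountably many such solutions. They are not related
by a rescaling of time, since the particle frequency is normalized to $1$ and
the periods $T$ differ. By part 2, the flow maps and their inverses are bounded
in every $C^k$ uniformly in time. The theorem does not cover discs and
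ellipses, and it gives one frequency in time only.

\subsection{Small divisors and loss of derivatives}
We look for coordinates in which the particles rotate uniformly and the
vorticity is a function $F$ of the radius. The linearized problem has the form
\begin{equation}\label{informal}
\Delta v-F'\,\partial_\theta\DD^{-1}v-\dot F=\text{error},
\end{equation}
where $\DD$ is a multiple of the material derivative and $\dot F$ is the
variation of the profile. The unknown $v$ must have zero mean on each invariant
torus. As in \cite{CS}, the variation $\dot F$ takes care of the averaged part
of the equation.

The operator $\partial_\theta\DD^{-1}$ contains the small divisors. For
admissible $\beta$ it is the identity on the modes which co-rotate with the
wave. On the other modes it loses two derivatives, which is exactly what
$\Delta^{-1}$ gains, and it does so with a constant $O(1/\beta)$. Hence
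(\ref{informal}) is a small perturbation of a Fredholm problem, and no further
parameters have to be excluded. The nonlinear problem still loses derivatives,
and we solve it by a Newton scheme in spaces of analytic functions.

Several devices in the proof are known. Badly approximable frequencies were
used by Bambusi \cite{Bam} to obtain periodic solutions of semilinear wave
equations. The division by the amplitude is that of Crandall and Rabinowitz
\cite{CR}. The auxiliary parameter $\mu$ below comes from a classical proof of
the Lyapunov center theorem. The iteration by Lie series is the usual one in KAM
theory, and the Zernike norms are taken from Arioli and Koch \cite{AK}.

\subsection{Notation}
On $\Db$ we use $y=(y_1,y_2)$, $\zeta=y_1+iy_2=re^{i\theta}$ and $I=r^2/2$.
The identity map is also denoted $y$. We have $dy=dI\,d\theta$ and
$\{I,u\}=u_\theta$. A prime denotes $d/dI$, and $\langle u\rangle$ is the mean
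in $\theta$. For a pair of functions $\xi=(\xi^1,\xi^2)$ we set
\begin{equation}
\Delta_\xi u=\{\xi^1,\{\xi^1,u\}\}+\{\xi^2,\{\xi^2,u\}\}.
\end{equation}
Then $\Delta_y=\Delta$, and $(\Delta_\xi u)\circ X=\Delta_{\xi\circ X}(u\circ X)$
if $X$ is area-preserving. Such maps are always taken to preserve orientation.

Functions may also depend on a phase $\varphi\in\T=\R/2\pi\mathbb Z$. Brackets
and compositions are taken at fixed $\varphi$. We expand
$u=\sum u_{\ell pq}e^{i\ell\varphi}Z_{p,q}$, where $Z_{p,q}$ are the Zernike
polynomials, of degree $p+q$ and angular mode $p-q$. The space $\cA_{\tau,a}$ is
defined by the norm
\begin{equation}
\|u\|_{\tau,a}=\sum|u_{\ell pq}|\,(1+p+q)^a\,e^{\tau(|\ell|+p+q)}.
\end{equation}
Its properties are collected in the Appendix.

\section{The reduced equations}\label{sec:reduction}
The dilation $\psi\mapsto c^2\psi(t,\cdot/c)$ preserves (\ref{euler}) and the
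time scale. From now on we replace $\Omega_\eps$ by its dilate of area $\pi$.
Its boundary is $r=\rho_\eps(\theta)$, with
$\rho_\eps=1+\eps(g-g_0)+O(\eps^2)$ and $\langle\rho_\eps^2\rangle=1$.

\subsection{An approximate steady-state}
Set
\begin{equation}
\kappa=16\sum_{k\geq3}k(k-1)^2(k-2)|g_k|^2,\qquad
V(I)=\frac8\kappa\sum_{k\geq2}k(k-1)^2|g_k|^2(2I)^{k-2}.
\end{equation}
By (ND), $\kappa>0$. The series for $V$ has radius of convergence larger than
$1/2$. The function $W=V'$ satisfies
\begin{equation}\label{W}
0<W\leq1\quad\text{on}\ (0,\tfrac12],\qquad W(\tfrac12)=1,
\end{equation}
and $W(0)>0$ if $g_3\neq0$.

\begin{proposition}[Coordinates on $\Omega_\eps$]\label{prop:coord}
There are area-preserving diffeomorphisms
$\Xi^\eps\colon\Db\to\overline\Omega_\eps$ and functions $U^\eps$, both analytic
in $(\eps,y)$ near $\{0\}\times\Db$, such that $\Xi^0=y$, $U^0=V(I)$ and
\begin{equation}\label{approx}
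\Delta_{\Xi^\eps}I=2+\kappa\eps^2U^\eps .
\end{equation}
\end{proposition}
\startproof
\step{An area-preserving parametrization}
Let $k_\eps(\theta)$ be the solution with zero mean of
$\partial_\theta k_\eps=-\partial_\eps(\rho_\eps^2/2)$. Let $\tilde\rho_\eps$
and $\tilde k_\eps$ be the harmonic extensions to $\D$. They are analytic near
$\{0\}\times\Db$, since the Fourier coefficients decay exponentially. The map
$\Upsilon_\eps(y)=\tilde\rho_\eps(y)y$ is close to the identity. Put
$K_\eps=\tilde k_\eps\circ\Upsilon_\eps^{-1}$, and let $\Xi$ solve
$\partial_\eps\Xi=\nabla^\perp K_\eps(\Xi)$ with $\Xi=y$ at $\eps=0$.

In the variables $(I,\theta)$ this flow reads $\dot I=-\partial_\theta K_\eps$,
$\dot\theta=\partial_IK_\eps$. It carries along the curves $I=\rho_\eps^2/2$,
because
\[
\frac d{d\theta}K_\eps(\rho_\eps^2/2,\theta)=\partial_\theta k_\eps
=-\partial_\eps(\rho_\eps^2/2).
\]
Thus $\Xi$ maps $\Db$ onto $\overline\Omega_\eps$. At $\eps=0$ the velocity
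$\nabla^\perp\tilde k_0$ is antiholomorphic, with normal component $g-g_0$ on
the circle. In complex notation this gives
\begin{equation}\label{firstorder}
\Xi=\zeta+2\eps\sum_{k\geq1}\overline{g_k}\,\bar\zeta^{k-1}+O(\eps^2).
\end{equation}
\stopstep

\step{The vorticity to second order}
The function $\Delta_\Xi I$ is the vorticity of the velocity field
$\Xi_\theta\circ\Xi^{-1}$, pulled back to $\D$. Let $A=\partial_\zeta\Xi$ and
$B=\partial_{\bar\zeta}\Xi$, so that $|A|^2-|B|^2=1$. With $z=x_1+ix_2$ we have
$\partial_z=\bar A\partial_\zeta-\bar B\partial_{\bar\zeta}$. Also
$\partial_\zeta\Xi_\theta=A_\theta+iA$ and
$\partial_{\bar\zeta}\Xi_\theta=B_\theta-iB$. Therefore
\[
\Delta_\Xi I=2\,{\rm Im}\,\partial_z\Xi_\theta
=2+4|B|^2+2\,{\rm Im}\,(\bar AA_\theta-\bar BB_\theta).
\]
By (\ref{firstorder}), $A=1+O(\eps^2)$ and
$B=2\eps\sum_{k\geq2}(k-1)\overline{g_k}\,\bar\zeta^{k-2}+O(\eps^2)$. Hence
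$\Delta_\Xi I=2+\eps^2N+O(\eps^3)$, where
\[
\langle N\rangle=\sum_{k\geq2}4(k-1)^2|g_k|^2r^{2k-4}\big(4+2(k-2)\big)=\kappa V .
\]
\stopstep

\step{Removing the non-radial part}
Let $\chi$ be the solution with $\langle\chi\rangle=0$ of
$\Delta\chi_\theta=\langle N\rangle-N$, $\chi_{|\partial\D}=0$. It is analytic on
$\Db$ by Lemma~\ref{lem:zernike}. Let $\Phi$ be the time-one flow of
$\eps^2\nabla^\perp\chi$, which preserves $\Db$, and set $\Xi^\eps=\Xi\circ\Phi$.
Since $I\circ\Phi^{-1}=I+\eps^2\chi_\theta+O(\eps^4)$,
\[
\Delta_{\Xi^\eps}I=\big(\Delta_\Xi(I\circ\Phi^{-1})\big)\circ\Phi
=2+\eps^2(N+\Delta\chi_\theta)+O(\eps^3)=2+\kappa\eps^2V+O(\eps^3).
\]
We define $U^\eps$ by (\ref{approx}).
\stopproof

\subsection{The conjugacy problem}
Given an integer $m\geq2$ and an admissible $\beta$, set
\begin{equation}
\DD=\partial_\theta-\beta(\partial_\theta+m\partial_\varphi).
\end{equation}
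Let $\xi$ and $U$ be given and independent of $\varphi$. We look for a number
$\lambda$, a profile $F(I)$, a function $\eta(\varphi,y)$ vanishing on
$\partial\D$, and area-preserving diffeomorphisms $X(\varphi,\cdot)$ of $\Db$
such that
\begin{align}
\DD(u\circ X)&=(\DD u+\{\eta,u\})\circ X\qquad\text{for all smooth }u,\label{conj}\\
(\Delta_\xi\eta-\lambda U)\circ X&=F(I).\label{profile}
\end{align}

\begin{lemma}\label{lem:reduction}
Suppose that (\ref{conj})--(\ref{profile}) hold with $\xi=\Xi^\eps$, $U=U^\eps$
and
\begin{equation}\label{match}
\lambda=\kappa\eps^2(\beta-1).
\end{equation}
Let $\delta=1/(\beta-1)$ and $\nu=\beta\delta$. Then
\begin{equation}\label{psi}
\psi(t,\Xi^\eps(y))=I-\delta\eta(m\nu t,y)
\end{equation}
defines a solution of (\ref{euler}). With $Y_t=\Xi^\eps\circ X(m\nu t,\cdot)$,
its trajectories are $t\mapsto Y_t(R_ty)$, and
$\omega(t,Y_t(y))=2-\delta F(I)$.
\end{lemma}
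\startproof
We have $-\delta\DD=\partial_\theta+m\nu\partial_\varphi$. Multiplying
(\ref{conj}) by $-\delta$ gives
\[
(\partial_\theta+m\nu\partial_\varphi)(u\circ X)
=\big(m\nu u_\varphi+\{I-\delta\eta,u\}\big)\circ X .
\]
Thus $t\mapsto X(m\nu t,R_ty)$ is a trajectory of the Hamiltonian
$I-\delta\eta(m\nu t,\cdot)$, and $\Xi^\eps$ maps it to a trajectory of $\psi$.
By (\ref{approx}) and (\ref{match}),
\[
\omega\circ\Xi^\eps=2+\kappa\eps^2U^\eps-\delta\Delta_{\Xi^\eps}\eta
=2-\delta(\Delta_{\Xi^\eps}\eta-\lambda U^\eps).
\]
By (\ref{profile}), this is constant along each trajectory.
\stopproof

\section{The solution operator}\label{sec:solution}
In this Section we solve (\ref{conj})--(\ref{profile}) for $(\xi,U)$ near
$(y,V)$. The number $\lambda$ is an unknown, and (\ref{match}) is ignored until
Section~\ref{sec:proof}. The integer $m\geq2$ is fixed.

Let $\ls$ be the first Dirichlet eigenvalue of $-\Delta u=\lambda Wu$ among
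functions of the form $u=f(r)\cos m\theta$. It is simple, and we let $f$ be an
eigenfunction with $f>0$ on $(0,1)$. By Frobenius' method, $r^{-m}f$ is a power
series in $I$ with radius of convergence larger than $1/2$. The form
\begin{equation}
Q(u)=\int_\D|\nabla u|^2-\ls Wu^2
\end{equation}
is positive definite on the functions in $H^1_0(\D)$ whose angular modes satisfy
$|k|>m$. Set
\begin{equation}
e_1=f\cos(m\theta-\varphi),\qquad e_2=f\sin(m\theta-\varphi),\qquad b=We_2 .
\end{equation}
Fix $\sigma>0$ so small that $V,W,e_1,e_2$ belong to $\cA_{5\sigma,0}$ and
\begin{equation}\label{data}
\|\Xi^\eps-y\|_{4\sigma,0}+\|U^\eps-V\|_{4\sigma,0}\leq C|\eps|
\end{equation}
for small $\eps$. This is possible by Proposition~\ref{prop:coord} and
Lemma~\ref{lem:zernike}. Constants in this Section may depend on $g$, $m$ and
$\sigma$, but not on $\beta$.

\subsection{Linear estimates}
For the basis function $e^{i\ell\varphi}Z_{p,q}$, put $k=p-q$ and $j=k+m\ell$.
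Then $\DD$ acts on it as multiplication by $i(k-\beta j)$. We let $P_0$, $P_1$,
$P_2$ be the projections onto the modes
\[
j=k=0,\qquad\quad j=0,\ k\neq0,\qquad\quad j\neq0,
\]
respectively. They commute with $\Delta$, with multiplication by functions of
$I$, and with restriction to the boundary. The range of $P_0$ consists of the
functions of $I$ alone.

\begin{lemma}[Small divisors]\label{lem:divisors}
Let $\beta$ be admissible and $P_0v=0$. Then $\chi=\DD^{-1}v$ satisfies
\begin{equation}
\|\chi\|_{\tau,1}\leq\|v\|_{\tau,2},\qquad
\|\chi_\theta-P_1v\|_{\tau,0}\leq\frac8\beta\|v\|_{\tau,2}.
\end{equation}
If $v$ vanishes on $\partial\D$, then so does $\chi$.
\end{lemma}
\startproof
On the range of $P_1$ we have $\DD=\partial_\theta$. Let $j\neq0$. If
$|k|\geq\beta|j|/2$, then (\ref{adm}) gives $|k-\beta j|\geq\beta/(8|k|)$.
Otherwise $|k-\beta j|\geq\beta/2$. In both cases
\[
|k-\beta j|^{-1}\leq\frac8\beta(1+|k|)\leq\frac8\beta(1+p+q),
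\]
and the estimates follow. The last statement holds because $\DD^{-1}$ multiplies
each Fourier mode in $(\varphi,\theta)$ by a constant.
\stopproof

Let $\mathcal V_\tau$ be the space of $v\in\cA_{\tau,2}$ such that
\[
P_0v=0,\qquad v_{|\partial\D}=0,\qquad
\iint Wve_1\,dy\,d\varphi=\iint Wve_2\,dy\,d\varphi=0 .
\]

\begin{lemma}[The model operator]\label{lem:model}
The operator
\begin{equation}
\cM\colon\mathcal V_\tau\times\C^2\to(1-P_0)\cA_{\tau,0},\qquad
\cM(v,\alpha,\mu)=\Delta v+\ls WP_1v+\alpha We_1+\mu We_2 ,
\end{equation}
is invertible, with inverse bounded uniformly for $\sigma\leq\tau\leq2\sigma$.
\end{lemma}
\startproof
By Lemma~\ref{lem:zernike}, $\Delta$ with the Dirichlet condition is an
isomorphism from $(1-P_0)\cA_{\tau,2}$ to $(1-P_0)\cA_{\tau,0}$. The range of
$P_1$ contains finitely many basis functions of each degree $p+q$. Hence
$P_1\colon\cA_{\tau,2}\to\cA_{\tau,0}$ is compact. We have imposed two
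constraints and added two parameters, so $\cM$ is Fredholm of index zero.

Suppose that $\cM(v,\alpha,\mu)=0$. Then $\Delta P_2v=0$, so $v=P_1v$.
Integrating against $e_1$ and $e_2$ gives $\alpha=\mu=0$. Thus
$(\Delta+\ls W)v=0$. The modes of $v$ have $k=-m\ell\neq0$. Those with $|k|>m$
vanish since $Q$ is positive on them. So $v$ is a combination of $e_1$ and
$e_2$, and the constraints give $v=0$.

Finally, the norm of an operator on a weighted $\ell^1$ space is the supremum
over basis vectors $u$ of the ratio of the norms of its image and of $u$. For
$\cM^{-1}$ each of these ratios is a sum of exponentials in $\tau$ with
non-negative coefficients. It is therefore convex, and bounded by its values at
$\sigma$ and $2\sigma$.
\stopproof

\subsection{Construction of the solution operator}
We allow complex data, in order to obtain holomorphic dependence.

\begin{proposition}\label{prop:solution}
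There exist $s_0,\beta_0,C>0$ with the following property. Let
$\beta\geq\beta_0$ be admissible. Let $s\in\C$, and let $\xi$, $U$ be
independent of $\varphi$, with
\begin{equation}\label{small}
|s|<s_0,\qquad \|\xi-y\|_{4\sigma,0}+\|U-V\|_{4\sigma,0}<|s|^2 .
\end{equation}
Then there are $X,h,F(I)\in\cA_{\sigma,2}$ and $\lambda\in\C$, depending
holomorphically on $(s,\xi,U)$, such that
\begin{equation}\label{bounds}
\|X-y\|_{\sigma,2}+\|F+\ls V\|_{\sigma,2}+|\lambda-\ls|
+|s|^{-1}\|h-se_1\|_{\sigma,2}\leq C|s| ,
\end{equation}
and the following hold.
\begin{enumerate}
\item If $s,\xi,U$ are real, then so are $X,h,F,\lambda$. Each
$X(\varphi,\cdot)$ is an area-preserving diffeomorphism of $\Db$, the function
$\eta=h\circ X^{-1}$ vanishes on $\partial\D$, and
(\ref{conj})--(\ref{profile}) hold.
\item If $(\xi,U)=(y,V)$, then $X,h,F,\lambda$ do not depend on $\beta$. If
moreover $s$ is real, then $(I+\eta)\circ X=I$.
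\end{enumerate}
\end{proposition}
\startproof
\step{The iteration}
We construct functions $X_n,\xi_n,U_n,b_n,h_n$ and numbers $\lambda_n,\mu_n$,
starting from $y,\xi,U,b,0$ and $\ls,0$ at $n=0$. Set
\begin{equation}
w_n=\Delta_{\xi_n}h_n-\lambda_nU_n+\mu_nb_n,\qquad
F_n=P_0w_n,\qquad E_n=(1-P_0)w_n .
\end{equation}
The aim is to make $E_n$ tend to zero. A step is determined by numbers
$\dot\lambda,\dot\mu$ and a function $v$ with $P_0v=0$ and
$v_{|\partial\D}=0$. Put
\[
\chi=\DD^{-1}v,\qquad L=\{\chi,\cdot\},\qquad
\bar v=\int_0^1e^{\vartheta L}v\,d\vartheta ,
\]
where $e^{\vartheta L}$ is the Lie series of Lemma~\ref{lem:lie}, and define
\begin{equation}\label{update}
\begin{gathered}
(X_{n+1},\xi_{n+1},U_{n+1},b_{n+1})=e^L(X_n,\xi_n,U_n,b_n),\\
h_{n+1}=e^Lh_n+\bar v,\qquad
\lambda_{n+1}=\lambda_n+\dot\lambda,\qquad \mu_{n+1}=\mu_n+\dot\mu .
\end{gathered}
\end{equation}
Since $e^L$ preserves brackets,
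\begin{equation}\label{wnew}
w_{n+1}=e^L(w_n-\dot\lambda U_n+\dot\mu b_n)+\Delta_{\xi_{n+1}}\bar v .
\end{equation}
For $n\geq1$ let $\sigma_n=\sigma(1+2^{1-n})$ and
$z_n=|s|^{-1}\|E_n\|_{\sigma_n,0}$. With all norms equal to
$\|\cdot\|_{\sigma_n,2}$, set
\begin{align*}
\Theta_n={}&\|X_n-y\|+\|\xi_n-y\|+\|b_n-b\|+\|w_n+\ls V\|+|\lambda_n-\ls|\\
&+|s|^{-1}\big(\|U_n-V+sWe_1\|+\|h_n-se_1\|+|\mu_n|\big).
\end{align*}
\stopstep

\step{The first step}
For $n=0$ take $v=se_1$ and $\dot\lambda=\dot\mu=0$. Then $\chi=se_2/m$ and
$LV=-W\chi_\theta=-sWe_1$. By (\ref{small}) and Lemma~\ref{lem:lie}, in the norm
$\|\cdot\|_{2\sigma,4}$,
\[
U_1=V-sWe_1+O(|s|^2),\qquad h_1=se_1+O(|s|^2),
\]
and $X_1-y$, $\xi_1-y$, $b_1-b$ are $O(|s|)$. Hence, in $\|\cdot\|_{2\sigma,2}$,
\[
w_1=-\ls V+s(\Delta+\ls W)e_1+O(|s|^2)=-\ls V+O(|s|^2).
\]
We conclude that $\Theta_1+z_1\leq C|s|$.
\stopstep

\step{The linearized equation}
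Let $n\geq1$. Note that $\{\chi,F_n\}=-F_n'\chi_\theta$. With
$\alpha=s\dot\lambda$, we solve
\begin{equation}\label{linear}
\cM_n(v,\alpha,\dot\mu):=(1-P_0)\Big[\Delta_{\xi_n}v-F_n'\,\partial_\theta\DD^{-1}v
-\frac\alpha sU_n+\dot\mu b_n\Big]=-E_n
\end{equation}
in $\mathcal V_{\sigma_n}\times\C^2$. Suppose that $\Theta_n\leq1$. By
Lemma~\ref{lem:zernike}, in the norm $\|\cdot\|_{\sigma_n,0}$,
\begin{gather*}
\|(\Delta_{\xi_n}-\Delta)v\|\leq C\Theta_n\|v\|_{\sigma_n,2},\qquad
\|F_n'+\ls W\|\leq C\Theta_n,\\
\|s^{-1}(1-P_0)U_n+We_1\|+\|b_n-We_2\|\leq\Theta_n .
\end{gather*}
Together with Lemma~\ref{lem:divisors}, this gives
$\|\cM_n-\cM\|\leq C(\Theta_n+1/\beta)$. By Lemma~\ref{lem:model} we can fix
$c_1\in(0,1)$ and $\beta_0$ so that, if $\Theta_n\leq c_1$ and
$\beta\geq\beta_0$, then (\ref{linear}) has a unique solution, and
\begin{equation}\label{linest}
\|\chi\|_{\sigma_n,1}+\|v\|_{\sigma_n,2}+|s\dot\lambda|+|\dot\mu|\leq C|s|z_n .
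\end{equation}
\stopstep

\step{Convergence}
Assume that $\Theta_n\leq c_1$ and $z_n\leq2^{-n}$. If $s_0$ is small, then
Lemma~\ref{lem:lie} applies with $\tau=\sigma_n$ and
$d=\sigma_n-\sigma_{n+1}=\sigma2^{-n}$. Every fixed power of $1/d$ is at most
$C^n$. By (\ref{linest}), the increments of $X_n,\xi_n,U_n,b_n,h_n$ are at most
$C^n|s|z_n$ in $\|\cdot\|_{\sigma_{n+1},4}$. By (\ref{wnew}), the increment of
$w_n$ is at most $C^nz_n$ in $\|\cdot\|_{\sigma_{n+1},2}$. From (\ref{wnew}) and
(\ref{linear}),
\begin{align*}
E_{n+1}=(1-P_0)\Big[&(e^L-1-L)w_n+LE_n+(e^L-1)(\dot\mu b_n-\dot\lambda U_n)\\
&+\Delta_{\xi_{n+1}}(\bar v-v)+(\Delta_{\xi_{n+1}}-\Delta_{\xi_n})v\Big].
\end{align*}
In $\|\cdot\|_{\sigma_{n+1},0}$, the term containing $\dot\lambda$ is at most
$C^n|s|z_n^2$, and all the others are at most $C^n|s|^2z_n^2$. Thus, for some
$C_1\geq2$,
\begin{equation}
\Theta_{n+1}\leq\Theta_n+C_1^nz_n,\qquad z_{n+1}\leq C_1^nz_n^2 .
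\end{equation}
The numbers $\gamma_n=C_1^{n+1}z_n$ satisfy $\gamma_{n+1}\leq\gamma_n^2$ and
$\gamma_1\leq C|s|$. For $s_0$ small, the two assumptions of this step therefore
hold for all $n$, and $\Theta_n\leq C|s|$.

All the sequences converge in $\cA_{\sigma,2}$ or in $\C$, uniformly on the set
(\ref{small}), and $E_n\to0$. Call $X,h,F,\lambda,\mu$ the limits of
$X_n,h_n,w_n,\lambda_n,\mu_n$. They satisfy (\ref{bounds}), and $F=P_0F$. Each
step is holomorphic in $(s,\xi,U)$, hence so are the limits.
\stopstep

\step{Real data}
If the data are real, then so is the solution of (\ref{linear}), by uniqueness.
Since $\chi$ vanishes on $\partial\D$, the flow of $\nabla^\perp\chi$ preserves
$\Db$, and $e^{\vartheta L}$ is composition with this flow. Thus $X_n$ is an
area-preserving diffeomorphism of $\Db$, we have
$(\xi_n,U_n,b_n)=(\xi,U,b)\circ X_n$, and $h_n$ vanishes on $\partial\D$. The
limit $X$ maps $\Db$ onto $\Db$, has Jacobian one, and is $C^1$-close to the
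identity. So it is an area-preserving diffeomorphism.

We claim that for all smooth $u$,
\begin{equation}\label{conjn}
\DD(u\circ X_n)=(\DD u)\circ X_n+\{h_n,u\circ X_n\}.
\end{equation}
This is clear for $n=0$. Since $\DD$ is a derivation of the bracket,
$\DD L-L\DD=\{v,\cdot\}$. Hence
\[
\frac d{d\vartheta}\,e^{\vartheta L}\DD e^{-\vartheta L}=-\{e^{\vartheta L}v,\cdot\},
\qquad\text{so that}\qquad
\DD e^Lu=e^L\DD u+\{\bar v,e^Lu\}.
\]
With (\ref{update}), this gives the induction step. Letting $n\to\infty$ in
(\ref{conjn}), we obtain (\ref{conj}). We also obtain $w\circ X=F(I)$, where
\[
w=\Delta_\xi\eta-\lambda U+\mu b .
\]
\stopstep

\step{The parameter $\mu$ vanishes}
This is conservation of energy. Apply (\ref{conj}) to $u=w$. Since $\DD F=0$, we
find $\DD w+\{\eta,w\}=0$, that is,
\[
\beta m\,w_\varphi=\{\Psi,w\},\qquad \Psi=(1-\beta)I+\eta .
\]
As $\Psi$ is constant on $\partial\D$, this implies $\int_\D\Psi w_\varphi=0$.
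Integrating in $\varphi$ gives $\iint\eta w_\varphi=0$. Now $\xi$ and $U$ do not
depend on $\varphi$, and $\eta$ vanishes on $\partial\D$, so
\[
\iint\eta\,\Delta_\xi\eta_\varphi
=-\frac12\sum_{i}\iint\partial_\varphi\{\xi^i,\eta\}^2=0 .
\]
Therefore $\mu\iint\eta b_\varphi=0$. But $b_\varphi=-We_1$ and
$\eta=se_1+O(s^2)$, so the integral is not zero if $s_0$ is small. Hence $\mu=0$,
and (\ref{profile}) holds.
\stopstep

\step{Unperturbed data}
Let $(\xi,U)=(y,V)$ and $S_\vartheta(\varphi,y)=(\varphi+m\vartheta,R_\vartheta y)$.
The $S$-invariant functions form the range of $P_0+P_1$. We claim that
$U_n,b_n,h_n$ are $S$-invariant and that
$\xi_n\circ S_\vartheta=R_\vartheta\xi_n$. If this holds for some $n\geq1$, then
$\cM_n$ commutes with $S_\vartheta$ and $E_n$ is invariant. So $v$ is invariant
by uniqueness, and the claim holds for $n+1$. In the first step $v=se_1$ is
invariant as well.

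Thus $v=P_1v$ and $\chi_\theta=v$ at every step, and $\beta$ never enters.
Moreover $LI=-v$, so $e^LI=I-\bar v$. For real $s$ it follows by induction that
$I\circ X_n+h_n=I$. In the limit, $(I+\eta)\circ X=I$.
\stopproof

\section{Distribution functions and the unperturbed branch}\label{sec:branch}
Let $\Lambda(s)$ be the value of $\lambda$ in Proposition~\ref{prop:solution}
for $(\xi,U)=(y,V)$. By (\ref{bounds}), this branch of solutions extends
holomorphically to $s=0$, with $\Lambda(0)=\ls$. Freeze $\varphi=0$. For real $s$
the function $H=I+\eta$ satisfies $H\circ X=I$. Hence
\begin{equation}\label{steady}
\Delta\eta-\Lambda(s)V(I)=F(H),\qquad |\{H<c\}|=2\pi c\quad(0\leq c\leq\tfrac12).
\end{equation}
This is a problem of the type studied in \cite{CS}, in which a distribution
function is prescribed and $F$ is unknown. To satisfy (\ref{match}) in a given
domain, we need $\Lambda$ to vary along the branch.

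\begin{proposition}\label{prop:branch}
If $m$ is sufficiently large, then $\Lambda$ is not constant.
\end{proposition}
\startproof
In this proof $C$ depends only on $V$, and not on $m$. Suppose that
$\Lambda\equiv\ls$. Set $u=f^2$ and $\eta_0=u'/4$. These are functions of $I$
which vanish at $I=1/2$, and $u$ vanishes also at $I=0$. We derive two
incompatible bounds for $Q(\eta_0)$.

\step{Expansion to third order}
Put $\Gamma=F+\ls V$. By (\ref{steady}),
\[
\Delta\eta+\ls\big(V(I+\eta)-V(I)\big)=\Gamma(I+\eta).
\]
Both $\eta$ and $\Gamma$ are analytic in $s$ and vanish at $s=0$. Write
$\eta=\sum_{i\geq1}s^i\eta_i$ and $\Gamma=\sum_{i\geq1}s^i\Gamma_i$, where
$\eta_1=f\cos m\theta$ and each $\eta_i$ vanishes on $\partial\D$. With
$\mathcal L=\Delta+\ls W$, the first order gives $\Gamma_1=\mathcal L\eta_1=0$.
The next two give
\begin{align}
\mathcal L\eta_2+\tfrac12\ls W'\eta_1^2&=\Gamma_2,\label{o2}\\
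\mathcal L\eta_3+\ls W'\eta_1\eta_2+\tfrac16\ls W''\eta_1^3&=\Gamma_2'\eta_1+\Gamma_3 .\label{o3}
\end{align}
By (\ref{steady}), $\int_\D\mathcal G(H)=\int_\D\mathcal G(I)$ for every smooth
function $\mathcal G$. At order $s^2$ this reads
\begin{equation}\label{constraint}
\int_\D\mathcal G'(I)\eta_2+\tfrac12\mathcal G''(I)\eta_1^2=0 .
\end{equation}
Since $\langle\eta_1^2\rangle=u/2$, an integration by parts in $I$ gives
$\langle\eta_2\rangle=\eta_0$.
\stopstep

\step{A lower bound}
Let $\tilde\eta$ be the part of $\eta_2$ proportional to $\cos2m\theta$. By
(\ref{o2}),
\[
\Gamma_2=\mathcal L\eta_0+\tfrac14\ls W'u,\qquad
\mathcal L\tilde\eta=-\tfrac14\ls W'u\cos2m\theta .
\]
Multiply (\ref{o3}) by $\eta_1$ and integrate over $\D$. The left-hand side gives
\[
\tfrac12\ls\int W'u\eta_0+2Q(\tilde\eta)+\tfrac1{16}\ls\int W''u^2 .
\]
By (\ref{constraint}) with $\mathcal G'=\Gamma_2$, the right-hand side gives
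\[
-2\int\Gamma_2\eta_0=2Q(\eta_0)-\tfrac12\ls\int W'u\eta_0 .
\]
Now $\int W'u\eta_0=-\frac18\int W''u^2$ and $Q(\tilde\eta)\geq0$. Therefore
\begin{equation}\label{lower}
Q(\eta_0)=Q(\tilde\eta)-\tfrac1{32}\ls\int_\D W''u^2\geq-C\ls\int_\D u^2 .
\end{equation}
\stopstep

\step{An upper bound}
In the rest of this proof, $t=\log r$ and integrals are over $-\infty<t<0$. The
equation for $f$ is $f_{tt}=qf$, where $q=m^2-\ls e^{2t}W$, and
\[
\ls=\min_{\phi(0)=0}\frac{\int\phi_t^2+m^2\phi^2}{\int e^{2t}W\phi^2}.
\]
By (\ref{W}), $\ls\geq m^2$. Fixed test functions supported near $t=0$ show that
$\ls/m^2\to1$ as $m\to\infty$.

We have $\eta_0=\frac14e^{-2t}u_t$ and $u_{ttt}=4qu_t+2q_tu$. Also $u=u_t=0$ at
$t=0$, and $u$ and its derivatives are $O(e^{2mt})$ as $t\to-\infty$.
Integrating by parts,
\begin{align*}
\int\big((e^{-2t}u_t)_t\big)^2&=-\int e^{-4t}u_t(u_{ttt}-4u_{tt}+4u_t)\\
&=\int e^{-4t}(4-4q)u_t^2+\int(e^{-4t}q_t)_t\,u^2 .
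\end{align*}
Since $\ls e^{2t}W=m^2-q$, it follows that
\begin{equation}
\frac8\pi Q(\eta_0)=\int e^{-4t}(4-3q-m^2)u_t^2+\int(e^{-4t}q_t)_t\,u^2 .
\end{equation}
Here $q\geq m^2-\ls$, so $4-3q-m^2\leq-m^2/2$ for large $m$. Moreover
$|(e^{-4t}q_t)_t|\leq C\ls e^{-4t}$. Comparing with (\ref{lower}), we obtain for
large $m$
\begin{equation}\label{reverse}
\int e^{-4t}u_t^2\leq C\int e^{-4t}u^2 .
\end{equation}
\stopstep

\step{Concentration near the boundary}
Fix $0<c<1/2$. For large $m$ and $t\leq-c$ we have
$q\geq m^2-\ls e^{-2c}>cm^2$. The function $p=f_t/f$ satisfies $p_t=q-p^2$ and
tends to $m$ as $t\to-\infty$. Hence $p\geq\sqrt c\,m$ for $t\leq-c$, and there
$u^2\leq u_t^2/(4cm^2)$. On $[-c,0]$ we use Poincar\'e's inequality, since
$u(0)=0$. Altogether,
\[
\int e^{-4t}u^2\leq\Big(\frac1{4cm^2}+c^2e^{4c}\Big)\int e^{-4t}u_t^2 .
\]
Choosing $c$ small and then $m$ large contradicts (\ref{reverse}).
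\stopproof

\section{Proof of Theorem~\ref{main}}\label{sec:proof}
\noindent\textbf{Outline of proof}\\
For given $\eps$ and $\beta$, Proposition~\ref{prop:solution} provides a curve of
solutions of the reduced equations, parametrized by the amplitude $s$. Along it
$\lambda$ stays close to $\Lambda(s)$. Since $\Lambda$ is not constant, we can
choose $s$ so that (\ref{match}) holds.

\setcounter{step}{0}
\step{Choice of the amplitude}
Fix $m$ as in Proposition~\ref{prop:branch}. Since $\Lambda$ is analytic, there
are arbitrarily small $0<s_1<s_2<s_0$ with $\Lambda(s_1)\neq\Lambda(s_2)$. We take
them so small that, by (\ref{bounds}), every solution with real data and
$0<s\leq s_2$ has the following properties:
\begin{itemize}
\item $\lambda>0$ and $\iint\eta e_1\neq0$;
\item $F'(1/2)\neq0$;
\item $F'\neq0$ on $[0,1/2]$, in the case $g_3\neq0$.
\end{itemize}
Choose $0<c_-<c_+$ such that $[\kappa c_-,\kappa c_+]$ lies strictly between
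$\Lambda(s_1)$ and $\Lambda(s_2)$.

By (\ref{data}), for small $\eps$ the data $(\Xi^\eps,U^\eps)$ satisfy
(\ref{small}) for all $s\in[s_1,s_2]$. Let $\lambda(s,\eps,\beta)$ be the
corresponding value of $\lambda$. It is real and continuous in $s$. Consider the
data
\[
\big(y+\vartheta(\Xi^\eps-y),\ V+\vartheta(U^\eps-V)\big),\qquad
\vartheta\in\C,\quad|\vartheta|<s_1^2/(C|\eps|).
\]
For these data $\lambda$ is a bounded holomorphic function of $\vartheta$, equal to
$\Lambda(s)$ at $\vartheta=0$. By the Schwarz lemma,
\begin{equation}
|\lambda(s,\eps,\beta)-\Lambda(s)|\leq C|\eps|,\qquad s_1\leq s\leq s_2 ,
\end{equation}
uniformly for admissible $\beta\geq\beta_0$.

Now let $\eps\neq0$ be small and $c_-\leq\eps^2\beta\leq c_+$. Then
$\beta\geq\beta_0$, and $\kappa\eps^2(\beta-1)$ lies between
$\lambda(s_1,\eps,\beta)$ and $\lambda(s_2,\eps,\beta)$. By the intermediate
value theorem, (\ref{match}) holds for some $s\in[s_1,s_2]$.
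Lemma~\ref{lem:reduction} gives a solution of (\ref{euler}).
\stopstep

\step{Parts 1 and 2}
The maps $\Xi^\eps$ and $X$ are analytic with Jacobian one, so their inverses are
analytic. Hence so are $\eta$ and $\psi$. Since $\iint\eta e_1\neq0$, the first
harmonic of $\eta$ in $\varphi$ does not vanish. By (\ref{psi}), $\psi$ is not
steady, and its minimal period is $2\pi/(m\nu)=T$. The trajectories are given by
Lemma~\ref{lem:reduction}, and $\omega\circ Y_t=2-\delta F(I)$. If $g_3\neq0$,
then $F'$ does not vanish. The only critical point of $F(|y|^2/2)$ is then $y=0$,
and it is non-degenerate.
\stopstep

\step{Part 3}
Suppose that $\omega_t+K(t)\cdot\nabla\omega=0$ on an open set. By analyticity in
$x$, this holds on all of $\overline\Omega_\eps$ for $t$ in some interval. On the
boundary $\omega$ equals the constant $2-\delta F(1/2)$, and $\nabla\omega\neq0$
because $F'(1/2)\neq0$. Hence $K(t)$ is tangent to $\partial\Omega_\eps$.

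A circle whose center is at distance $O(\eps)$ from the origin has a radial
function whose modes $k\geq3$ are $O(\eps^2)$. So, by (ND), $\Omega_\eps$ is not a
disc for small $\eps\neq0$, and $K(t)=0$. Then $\omega_t=0$ on an interval of
time, and by analyticity for all time. This contradicts part 1.
\stopproof

\section{Appendix: spaces of analytic functions on the disc}
For $p,q\geq0$ and $N=p+q$, the Zernike polynomials are
\begin{equation}\label{rodrigues}
Z_{p,q}=\frac1{N!}\,\partial_\zeta^q\partial_{\bar\zeta}^p(|\zeta|^2-1)^N .
\end{equation}
They are orthogonal in $L^2(\D)$, with $\|Z_{p,q}\|^2_{L^2}=\pi/(N+1)$. They
satisfy $|Z_{p,q}|\leq1$ on $\Db$ and $Z_{p,q}=e^{i(p-q)\theta}$ on $\partial\D$.
As a function of the first coordinate on $S^3\subset\C^2$, $Z_{p,q}$ is a
spherical harmonic of degree $N$. We use the following theorem of Koornwinder
\cite{Koo}: \textit{the product of two Zernike polynomials is a linear combination
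of Zernike polynomials with non-negative coefficients.} Evaluating at $\zeta=1$
shows that these coefficients add up to one.

\begin{lemma}\label{lem:zernike}
Let $\sigma>0$, $\sigma/2\leq\tau\leq5\sigma$ and $0\leq a\leq4$. The constants
below depend only on $\sigma$.
\begin{enumerate}
\item $\cA_{\tau,a}$ is a Banach algebra, and
$\|u\|_{\tau-d,a}\leq Cd^{-a}\|u\|_{\tau,0}$ for $0<d<\tau$.
\item $\|\nabla_yu\|_{\tau,a}\leq C\|u\|_{\tau,a+1}$. For functions of $I$,
$\|F'\|_{\tau,0}\leq C\|F\|_{\tau,1}$.
\item The solution of $\Delta v=u$, $v_{|\partial\D}=0$ satisfies
$\|v\|_{\tau,2}\leq C\|u\|_{\tau,0}$.
\item The elements of $\cA_{\sigma,0}$ extend holomorphically to a fixed complex
neighborhood of $\T\times\Db$. Conversely, the functions which are holomorphic and
uniformly bounded on a given complex neighborhood form a bounded subset of
$\cA_{\tau',0}$ for some $\tau'>0$.
\end{enumerate}
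\end{lemma}
\startproof
Part 1 follows from Koornwinder's theorem, since the weights are submultiplicative
and increase with the degree.

Let $J=|\zeta|^2-1$. Then
$\partial_\zeta\partial_{\bar\zeta}J^{N+1}=(N+1)\big((N+1)J^N+NJ^{N-1}\big)$. With
(\ref{rodrigues}) this gives
\begin{equation}\label{recurrence}
\partial_\zeta(Z_{p+1,q}-Z_{p,q-1})=\partial_{\bar\zeta}(Z_{p,q+1}-Z_{p-1,q})
=(N+1)Z_{p,q},
\end{equation}
where polynomials with a negative index are zero. Hence
\[
\partial_\zeta Z_{p,q}=\sum_{i\geq0}(N-2i)Z_{p-1-i,q-i},
\]
and similarly for $\partial_{\bar\zeta}$. The weights of these terms decrease
geometrically in $i$, which proves the first bound of part 2. The second follows
in the same way. Indeed $Z_{p,p}=\mathsf P_p(4I-1)$, where $\mathsf P_p$ is the
Legendre polynomial, whose derivative is
$\sum_{i\geq0}(2p-1-4i)\mathsf P_{p-1-2i}$.

By (\ref{recurrence}), the solution of the Dirichlet problem with $u=Z_{p,q}$ is
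\[
v=\frac{Z_{p+1,q+1}-Z_{p,q}}{4(N+1)(N+2)}-\frac{Z_{p,q}-Z_{p-1,q-1}}{4N(N+1)},
\]
where the second fraction is omitted if $pq=0$. This proves part 3.

By parts 1 and 2, the derivatives of order $n$ of $u\in\cA_{\sigma,0}$ are bounded
by $(Cn)^n\|u\|_{\sigma,0}$, which gives the holomorphic extension. Conversely, an
analytic function on $\T\times\Db$ lifts to an analytic function on
$\T\times S^3$. Its expansion in Fourier modes and spherical harmonics has
exponentially decaying coefficients, with bounds depending only on the complex
neighborhood and on the supremum there.
\stopproof

\begin{lemma}[Lie series]\label{lem:lie}
There is $c_0>0$ with the following property. Let
$\sigma\leq\tau-d<\tau\leq4\sigma$, let $\|\chi\|_{\tau,1}\leq c_0d$, and put
$L=\{\chi,\cdot\}$. Then for $|\vartheta|\leq1$, $n\in\{1,2\}$ and $0\leq a\leq4$,
\begin{equation}
\Big\|e^{\vartheta L}u-\sum_{i<n}\frac{(\vartheta L)^i}{i!}u\Big\|_{\tau-d,a}
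\leq Cd^{-a-n}\|\chi\|_{\tau,1}^n\|u\|_{\tau,0}.
\end{equation}
The operator $e^{\vartheta L}$ preserves brackets. If $\chi$ is real and vanishes
on $\partial\D$, and $\vartheta$ is real, then it is composition with the
time-$\vartheta$ flow of $\nabla^\perp\chi$.
\end{lemma}
\startproof
Apply parts 1 and 2 of Lemma~\ref{lem:zernike} $i$ times, reducing the radius by
$d/(2i)$ each time. This gives
\[
\|L^iu\|_{\tau-d/2,0}\leq\big(Ci\|\chi\|_{\tau,1}/d\big)^i\|u\|_{\tau,0}.
\]
Since $i^i\leq e^ii!$, the exponential series converges geometrically for small
$c_0$. The remaining $d/2$ accounts for the weight $a$. Brackets are preserved
because $L$ is a derivation of the bracket. Finally, $e^{\vartheta L}u$ solves the
transport equation $\partial_\vartheta v=\nabla^\perp\chi\cdot\nabla v$, and the
vector field is tangent to $\partial\D$.
\stopproof

\end{document}
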